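\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\pf}{{\noindent \bf Proof.} }
\newcommand{\eop}{{ \vrule height7pt width7pt depth0pt}\par\bigskip}
\newcommand{\p}{\partial}
\newcommand{\tri}{\triangle}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Exponential Convergence of $C^r$ Splines on Domains Enclosed by
Piecewise Algebraic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
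\maketitle

\begin{abstract}
We prove that $C^r$ piecewise polynomials with exact homogeneous boundary
conditions approximate the solutions of linear second order elliptic problems
with analytic data at the rate $\exp(-bN^{1/(2n)})$ in the number $N$ of
degrees of freedom, on every bounded Lipschitz domain in $\RR^n$ with piecewise
algebraic boundary. No restriction is placed on the dimension, on the
singularities of the surfaces, or on the way they meet. The proof rests on an
analytic regularity theorem valid for all bounded semialgebraic domains.
\end{abstract}

\section{Introduction}

The solids produced by a CAD system are bounded by pieces of algebraic surfaces,
whether these are stored implicitly or as rational patches. It is therefore
natural to solve partial differential equations on them with splines that are
polynomial in the physical coordinates and satisfy the boundary conditions
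exactly. Davydov, Kostin and Saeed \cite{DKS} began this program for plane
domains bounded by conics. Davydov and Saeed \cite{DS} carried it to $C^1$
elements, with algebraic surfaces, higher smoothness and higher degree in view.
The error bounds for these spaces \cite{DKS,DY}, like those for web-splines
\cite{HRW} and the recent ones in \cite{BoG}, concern smooth solutions. On an
actual solid the solution is usually singular. In the experiments of \cite{DS}
the order already drops when two conics join with continuous curvature only.

The benchmark for singular solutions is the exponential convergence of the $hp$
finite element method. For plane domains with piecewise analytic boundary,
Babu\v{s}ka and Guo \cite{BG88a,BG88b} obtained the rate $\exp(-bN^{1/3})$. In
three dimensions they put forward the rate $\exp(-bN^{1/5})$ \cite{BG96}. For
polyhedra with flat faces the necessary regularity was established by Costabel,
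Dauge and Nicaise \cite{CDN}, and convergence proofs were given by Sch\"otzau,
Schwab and Wihler \cite{SSW,SS}. All these results start from a list of
admissible singularities. A general solid has curved edges whose angle varies and
may degenerate, tangential blends, and singular points of the surfaces
themselves. We know of no exponential convergence theorem for such solids, nor
for general polytopes in dimension $n\ge4$. The difficulty is that isotropic
refinement towards an edge is too expensive. One must know that the solution is
analytic \emph{along} each singular set, on a scale much larger than the distance
to it.

In this paper we prove exponential convergence on all Lipschitz domains with
piecewise algebraic boundary, and on many non-Lipschitz ones, in every dimension
and for every order of smoothness $r$. With the domain $\Omega$ we associate a
finite set of polynomials. Their level sets, taken at geometrically graded
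heights, cut $\Omega$ into $O(\ell^n)$ cells. The Galerkin solution $u_\ell$ in
the space of $C^r$ splines of degree proportional to $\ell$ on this partition
satisfies
$$
\|u-u_\ell\|_{H^1(\Omega)}\le C\exp\big(-bN^{1/(2n)}\big),
$$
where $N$ is the dimension of the space (Theorem~\ref{main}). Behind this is a
regularity result that holds on every bounded semialgebraic domain
(Theorem~\ref{reg}). On each cell, however long, thin and curved, the solution is
an analytic function of $n$ of the polynomials, with a uniform radius of
convergence.

Our proof does not classify singularities. We show that an algebraic arc which
avoids certain hypersurfaces extends to a Lipschitz motion of the whole space
that preserves $\Omega$ and is holomorphic in time (Theorem~\ref{motion}). The
solution is then holomorphic along the arc, by the change of variables familiar
from work on shape holomorphy \cite{CSZ}. Lipschitz isotopies of singular sets go
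back to Mostowski \cite{Mos} and Parusi\'nski \cite{Par}. Isotopies analytic in
time, but in general not Lipschitz, were constructed by Parusi\'nski and
P\u{a}unescu \cite{PP}. We need both properties, with constants that stay bounded
near the singular set. We obtain them by combining Valette's regular families of
hypersurfaces and his fibrewise construction of bi-Lipschitz maps \cite{Val} with
Bernstein inequalities for algebraic functions \cite{RY}. The idea of covering a
semialgebraic set by logarithmically many analytic charts is due to Yomdin
\cite{Yom} and was developed by Binyamini and Novikov \cite{BN}. The local
approximations are joined as in the partition of unity method \cite{MB}.

Section~2 defines the splines and collects facts about algebraic functions.
Section~3 constructs the motions, and Section~4 derives the regularity theorem.
Section~5 proves the error bound and discusses its limitations.

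\section{$C^r$ piecewise polynomials on piecewise algebraic domains}

Let $\Omega\subset\RR^n$ be a bounded open set, and let
$\delta(x):=\dist(x,\RR^n\setminus\Omega)$. We consider the problem of finding
$u\in H^1_0(\Omega)$ such that
\begin{equation}\label{pde}
a(u,v):=\int_\Omega\sum_{|\alpha|,|\beta|\le1}A_{\alpha\beta}\,\p^\alpha u\cdot\p^\beta v\,dx
=\int_\Omega f\cdot v\,dx\quad\text{for all }v\in H^1_0(\Omega).
\end{equation}
The unknown may be vector valued, as in linear elasticity. In that case the
$A_{\alpha\beta}$ are matrices and all function spaces are understood
componentwise. Our assumptions are the following.
\begin{itemize}
\item[(a)] $\Omega$ is \emph{semialgebraic}, that is, a finite union of sets
given by finitely many polynomial equations and inequalities.
\item[(b)] $A_{\alpha\beta}$ and $f$ are real analytic in a neighborhood of
$\overline\Omega$.
\item[(c)] $a(v,v)\ge c\|v\|^2_{H^1(\Omega)}$ for all $v\in H^1_0(\Omega)$,
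with $c>0$.
\item[(d)] Hardy's inequality
$\|v/\delta\|_{L^2(\Omega)}\le C\|\nabla v\|_{L^2(\Omega)}$ holds for all
$v\in H^1_0(\Omega)$.
\end{itemize}
Condition (a) is satisfied whenever $\p\Omega$ consists of finitely many
algebraic or rational patches, trimmed along algebraic sets. Condition (d) holds
for all Lipschitz domains. More generally, it holds if the complement of $\Omega$
fills a fixed fraction of every small ball centered on $\p\Omega$ \cite{Lew}, so
outward cusps are allowed. We use (d) only in Section~5. By (b), (c) and
classical interior regularity \cite{Mor}, $u$ is real analytic in $\Omega$ and
\begin{equation}\label{interior}
|\p^\alpha u(x)|\le C_\alpha\,\delta(x)^{-n/2-|\alpha|},\qquad x\in\Omega.
\end{equation}

Let $\cQ$ be a finite set of nonconstant polynomials whose signs determine
membership in $\Omega$, and let $D$ be the sum of their degrees. Given
$\sigma>1$ and an integer $\ell\ge1$, we set
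\begin{equation}\label{param}
\tau:=\sigma^{-\ell},\qquad L:=(D+1)\ell,\qquad E:=\{0,\ldots,D\}^n.
\end{equation}
The partition $\tri_\ell$ consists of the connected components of what remains of
$\Omega$ after removing the hypersurfaces
$$
Q(x)=0,\qquad Q(x+\tau e)=\pm\sigma^k,\qquad Q\in\cQ,\quad e\in E,\quad k=-L,\ldots,L.
$$
The small shifts $\tau e$ will let us approximate across those parts of the zero
sets that run through the interior of $\Omega$. With $\PP_d$ denoting the
polynomials of total degree at most $d$, we define
$$
S^r_{d,0}(\tri_\ell):=\{s\in C^r(\Omega)\cap C(\overline\Omega):
s|_T\in\PP_d\text{ for }T\in\tri_\ell,\ s|_{\p\Omega}=0\}\subset H^1_0(\Omega).
$$
The complement of $m$ algebraic hypersurfaces of bounded degree in $\RR^n$ has
$O(m^n)$ components \cite{War}. Hence
\begin{equation}\label{dim}
\#\tri_\ell\le C\ell^n,\qquad \dim S^r_{d,0}(\tri_\ell)\le C\ell^n(d+1)^n.
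\end{equation}

To choose $\cQ$ we need some language for algebraic functions. We refer to
\cite{BPR} for the basic facts of semialgebraic geometry. A function is
semialgebraic if its graph is, and it need not be continuous. The
\emph{complexity} of a semialgebraic set is a bound on the number and the degrees
of the polynomials describing it. By the Tarski--Seidenberg theorem, a fixed
number of algebraic operations and compositions turns functions of bounded
complexity into functions of bounded complexity. Let $\DD^k_\rho\subset\CC^k$ be
the open polydisc of radius $\rho$ about the origin, and let
$\II^k_\rho:=\DD^k_\rho\cap\RR^k$.

\begin{definition}\rm
A \emph{patch} is a holomorphic map $\gamma:\DD^k_\rho\to\CC^m$ whose restriction
to $\II^k_\rho$ is real and semialgebraic. Its complexity is that of the graph of
this restriction. A patch with $k=1$ is an \emph{arc}. A patch \emph{avoids} a
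set $\cP$ of polynomials if, for each $P\in\cP$, the function $P\circ\gamma$
either has no zeros in $\DD^k_\rho$ or vanishes identically. A function
$F:\RR^m\to\RR$ is \emph{tame} along $\gamma$ if $F\circ\gamma$ extends
holomorphically from $\II^k_c$ to $\DD^k_c$ and the extension, still written
$F(\gamma(t))$, satisfies
$$
|F(\gamma(t))-F(\gamma(0))|\le C|t|\,|F(\gamma(0))|.
$$
\end{definition}

Here and below $c$, $C$ and the constants in $O(\cdot)$ are \emph{uniform}. They
may depend on the sets and functions that have been fixed, on an upper bound for
the complexity of the given patch and on a lower bound for its radius. They never
depend on the particular patch or point. We decrease $c$ finitely many times
without comment. Note that an indicator function is constant along any patch on
which it is tame.

We shall pass from one variable to several by the following observation.
\begin{itemize}
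\item[(P)] Let $g$ be real analytic near $0\in\RR^k$. Suppose that for each real
unit vector $\xi$ the function $t\mapsto g(t\xi)$ extends holomorphically to
$|t|<\rho$ with modulus at most $M$. Then the Taylor series of $g$ converges on
$\DD^k_{c\rho}$, where $c=c(k)$, and its sum has modulus at most $2M$.
\end{itemize}
Indeed, by Cauchy's estimate the homogeneous part $g_j$ of degree $j$ is bounded
by $M\rho^{-j}$ on the real unit sphere. Polarization then gives
$|g_j(t)|\le M(C|t|/\rho)^j$ for complex $t$.

The next lemma is a form of the Bernstein inequality for algebraic functions,
compare \cite{RY}.

\begin{lemma}\label{bern}
Let $g:\DD^k_\rho\to\CC$ be a patch. Then for $|t|<c$,
\begin{itemize}
\item[\rm(i)] $|g(t)-g(0)|\le C|t|\sup_{\II^k_\rho}|g|$;
\item[\rm(ii)] $|g(t)-g(0)|\le C|t|\,|g(0)|$ if $g$ has no zeros.
\end{itemize}
\end{lemma}

\pf
By (P), scaling and the Schwarz lemma, it suffices to take $k=1$, $\rho=1$, and
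to bound $\sup_{|t|\le1/2}|g|$ by $C\sup_{\II^1_1}|g|$ in case (i) and by
$C|g(0)|$ in case (ii). The real graph of $g$ lies in the zero set of a nonzero
polynomial of bounded degree. So the complex graph lies in the zero set of one of
its irreducible factors. Therefore $g=\sum a_jt^j$ is constant or takes each
value at most $p$ times, with $p$ bounded. Cartwright's theorem
\cite[Chapter~2]{Hay} states that such a function satisfies
$$
|g(t)|\le C(p)\max_{j\le p}|a_j|\,(1-|t|)^{-2p}.
$$
Those $g$ with $\max_{j\le p}|a_j|=1$ thus form a normal family, and no limit
function is identically zero. A limit cannot vanish on all of $(-1,1)$. By
Hurwitz's theorem a limit of functions without zeros does not vanish at $0$.
Hence the normalized functions satisfy $\sup_{\II^1_1}|g|\ge c$, and
$|g(0)|\ge c$ in case (ii).
\eop

\begin{lemma}\label{tame}
For every finite set $\cF$ of semialgebraic functions on $\RR^n$ there is a
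finite set $\cP$ of nonzero real polynomials with the following property. If a
patch $\gamma:\DD^k_\rho\to\CC^n$ avoids $\cP$ and $F\in\cF$, then $F\circ\gamma$
extends to a patch on $\DD^k_\rho$ that has no zeros or vanishes identically. In
particular, $F$ is tame along $\gamma$.
\end{lemma}

\pf
It is enough to treat one function $F$. Describe its graph by the signs of
$R_1,\ldots,R_m\in\RR[x,y]$, where $R_1=y$. For $x\in\CC^n$ consider the degrees
of the polynomials $R_i(x,\cdot)$, and the number of distinct roots of the
product of the nonzero ones among them. These numbers are determined by the
vanishing or nonvanishing at $x$ of finitely many real polynomials, namely
coefficients and subresultants \cite[Chapter~4]{BPR}. Let $\cP$ consist of these
polynomials.

Along a patch that avoids $\cP$ all these numbers are constant. The distinct
roots are therefore holomorphic functions on $\DD^k_\rho$ with disjoint graphs,
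and each of them annihilates a given $R_i$ either everywhere or nowhere. The
value $F(\gamma(0))$ is one of the roots, say $\theta(0)$, for otherwise the
graph of $F$ would contain a vertical segment. Since $\overline{\theta(\bar t)}$
is a root with the same value at $0$, the function $\theta$ is real on
$\II^k_\rho$. The signs of all $R_i(\gamma(t),\theta(t))$ are constant there, and
so $\theta=F\circ\gamma$. The statement about zeros follows from $R_1=y$, and
tameness follows from Lemma~\ref{bern}(ii).
\eop

\section{Holomorphic Lipschitz motions}

We first show that a bi-Lipschitz map nearly preserves the size of a polynomial
as soon as it preserves certain sets. This is close to Valette's comparison of
semialgebraic functions with products of powers of distances \cite{Val}. We give
a direct proof.

\begin{lemma}\label{size}
For every real polynomial $P$ there are a finite family $\cW$ of semialgebraic
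subsets of $\RR^n$ and a constant $C$ with the following property. If $\Phi$ is a
bijection of $\RR^n$ such that $\Phi$ and $\Phi^{-1}$ are $2$-Lipschitz and
$\Phi(W)=W$ for all $W\in\cW$, then $|P\circ\Phi|\le C|P|$.
\end{lemma}

\pf
We use induction on the degree $q$ of $P$, constants being trivial. Let
$P_j:=\max_{|\alpha|=j}|\p^\alpha P|$. Include in $\cW$ the families belonging to
all derivatives of $P$ of positive order. Applying the induction hypothesis to
$\Phi$ and to $\Phi^{-1}$, we get
\begin{equation}\label{derivs}
cP_j\le P_j\circ\Phi\le CP_j,\qquad 1\le j\le q.
\end{equation}
With a constant $\Lambda$ to be chosen, put $F_j:=|P|^{j-1}P_j-\Lambda P_1^j$,
and add to $\cW$ the sets
$$
W_1:=\{P=0\},\qquad W_j:=\{F_j=0,\ P_j\ne0\},\quad 2\le j\le q.
$$
On $W_j$, $j\ge2$, we have $|P|^{j-1}=\Lambda P_1^j/P_j$. So \eqref{derivs} gives
$|P(\Phi y)|\le C|P(y)|$ for all $y\in W_1\cup\cdots\cup W_q$.

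We claim that for every $x$ this union contains a point $y$ with
\begin{equation}\label{near}
|x-y|\le C\rho,\qquad \rho:=\min_{1\le j\le q}\big(|P(x)|/P_j(x)\big)^{1/j},
\end{equation}
where terms with $P_j(x)=0$ are omitted. Granting this, Taylor expansions at
$\Phi y$ and then at $x$ give
\begin{align*}
|P(\Phi x)|&\le C\Big(|P(\Phi y)|+\sum_j|\Phi x-\Phi y|^jP_j(\Phi y)\Big)\\
&\le C\Big(|P(y)|+\sum_j\rho^jP_j(y)\Big)\le C|P(x)|.
\end{align*}

To prove the claim we may assume $P(x)\ne0$. The definition of the $W_j$ is
compatible with translations, dilations and multiplication of $P$ by constants.
So we may take $x=0$, $P(0)=1$ and $\max_{j\ge1}P_j(0)=1$. In the unit ball $|P|$
and all $P_j$ are bounded by $C$, and there is a point $y_1$ with
$P_1(y_1)\ge c$. We fix $\Lambda$, depending only on $n$ and $q$, so that
$F_j(y_1)<0$ for all $j\ge2$.

For a small $\eps>0$ let $y_2$ minimize $|P(y)|^{1/q}+\eps\log(1+|y|)$.
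Comparison with $y=0$ shows that $|P(y_2)|\le1$ and
$R:=1+|y_2|\le\exp(1/\eps)$. Suppose that $P(y_2)\ne0$. Minimality implies
$RP_1\le q\eps|P|^{1-1/q}$ at $y_2$. Expanding the derivatives of $P$ at $y_2$
and evaluating them at $0$, we find $\max_{j\ge1}R^jP_j(y_2)\ge c$. For small
$\eps$ this maximum is attained at some $j\ge2$, and then at $y_2$
$$
\Lambda R^jP_1^j\le\Lambda(q\eps)^j|P|^{j-1}<|P|^{j-1}R^jP_j.
$$
Thus, with $\eps$ depending only on $n$ and $q$, either $P(y_2)=0$ or
$F_j(y_2)>0$ for some $j\ge2$.

Going from $y_1$ to $y_2$ along a segment, let $y$ be the first point at which
$P$ or some $F_j$ vanishes. If $P(y)=0$, then $y\in W_1$. Otherwise $q\ge2$ and
$F_q(y)\le0$, which implies $P_1(y)>0$ because $P_q$ is a positive constant. Then
$F_j(y)=0$ forces $P_j(y)\ne0$, so $y\in W_j$. This proves \eqref{near}.
\eop

The main external ingredient is the existence of regular families of
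hypersurfaces. By a graph in the direction of a unit vector $\lambda$ we mean a
set $\{y+\xi(y)\lambda:y\in\lambda^\perp\}$. The region below it is
$\{y+z\lambda:y\in\lambda^\perp,\ z\le\xi(y)\}$.

\begin{theorem}[Valette {\cite[Section~3]{Val}}]\label{valette}
Every semialgebraic set $X\subset\RR^n$ with empty interior is contained in a
union of semialgebraic sets $H_1,\ldots,H_b$, $b\ge2$, for which there are unit
vectors $\lambda_1,\ldots,\lambda_{b-1}$ with these properties.
\begin{itemize}
\item[\rm(i)] For $k<b$, the sets $H_k$ and $H_{k+1}$ are the graphs in the
direction $\lambda_k$ of Lipschitz functions $\xi_k\le\xi_k'$ defined on all of
$\lambda_k^\perp$.
\item[\rm(ii)] For $k<b-1$, the region below $H_{k+1}$ is the same for the
directions $\lambda_k$ and $\lambda_{k+1}$.
\end{itemize}
\end{theorem}

Following \cite{Val}, we use such a family to introduce coordinates. Let
$\psi_1:\RR^{n-1}\to H_1$ be the graph parametrization. Define
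$\psi_{k+1}(y)\in H_{k+1}$ recursively by
\begin{equation}\label{slide}
\psi_{k+1}(y)=\psi_k(y)+\eta_k(y)\lambda_k,\qquad \eta_k(y)\ge0.
\end{equation}
By (i), each $\psi_k:\RR^{n-1}\to H_k$ is a semialgebraic bi-Lipschitz bijection
and each $\eta_k$ is Lipschitz. Put $\zeta_1:=0$ and
$\zeta_{k+1}:=\zeta_k+\eta_k$. The map
$$
h_k(y,z):=\psi_k(y)+(z-\zeta_k(y))\lambda_k
$$
is a bi-Lipschitz bijection of $\RR^n$. It takes $\{z\le\zeta_k\}$ and
$\{z\le\zeta_{k+1}\}$ onto the regions below $H_k$ and $H_{k+1}$. Let $h:=h_k$ on
the slab $\zeta_k\le z\le\zeta_{k+1}$, $h:=h_1$ on the lower slab $z\le\zeta_1$,
and $h:=h_{b-1}$ on the upper slab $z\ge\zeta_b$. By \eqref{slide} and (ii), $h$
is a well defined bijection of $\RR^n$. A map that is Lipschitz on each of
finitely many closed sets covering $\RR^n$ is Lipschitz. Hence $h$ is
bi-Lipschitz. We write $h^{-1}(x)=(y(x),z(x))$ and set
$g_k(x):=z(x)-\zeta_k(y(x))$, so that $H_k=\{g_k=0\}$.

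\begin{theorem}\label{motion}
For every finite set $\cF$ of semialgebraic functions on $\RR^n$ there is a
finite set $\cQ_0$ of nonzero polynomials with the following property. For every
arc $\gamma$ in $\CC^n$ that avoids $\cQ_0$ there are maps
$\Phi_t:\RR^n\to\CC^n$, $t\in\DD^1_c$, such that
\begin{itemize}
\item[\rm(i)] $\Phi_0$ is the identity, $\Phi_t(\gamma(0))=\gamma(t)$, and each
trajectory $t\mapsto\Phi_t(x)$ is an arc of complexity at most $C$;
\item[\rm(ii)] $x\mapsto\Phi_t(x)-x$ is Lipschitz with constant at most
$C|t|\le1/2$;
\item[\rm(iii)] every $F\in\cF$ is tame along every trajectory.
\end{itemize}
All constants are uniform. In particular they do not depend on $x$ or on the
position of $\gamma$.
\end{theorem}

\pf
We use induction on $n$. For $n=0$ there is nothing to prove.

\emph{Choice of $\cQ_0$.}
Let $\cP$ be given by Lemma~\ref{tame} for $\cF$. Let $\cW$ be the union of the
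families that Lemma~\ref{size} provides for the members of $\cP$. Apply
Theorem~\ref{valette} to the union of the boundaries of the sets $W\in\cW$, which
has empty interior. Let $\cF'$ consist of the following functions on $\RR^{n-1}$:
the components of the $\psi_k$, the $\eta_k$, and the indicator functions of the
sets $\psi_k^{-1}(W)$, $W\in\cW$. The induction hypothesis gives a set $\cQ_0'$
for $\cF'$. Finally, let $\cQ_0$ be given by Lemma~\ref{tame} for the components
of $y(x)$, the functions $Q'(y(x))$ with $Q'\in\cQ_0'$, and $g_1,\ldots,g_b$.

\emph{Definition of $\Phi_t$.}
Let $\gamma$ avoid $\cQ_0$. Then $y\circ\gamma$ extends to an arc of bounded
complexity that avoids $\cQ'_0$. So there is a motion $\Psi_t$ of $\RR^{n-1}$
with the properties (i)--(iii) for this arc and $\cF'$. We abbreviate
$y_t:=\Psi_t(y)$. For $x=h(y,z)$ we set
\begin{equation}\label{lift}
\Phi_t(x):=
\begin{cases}
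\psi_k(y_t)+\nu_t\,\eta_k(y_t)\lambda_k,& z=\zeta_k(y)+\nu\eta_k(y),\ 0\le\nu\le1,\\
\psi_1(y_t)-(1+\beta_0(t))\nu\lambda_1,& z=\zeta_1(y)-\nu,\ \nu\ge0,\\
\psi_b(y_t)+(1+\beta_b(t))\nu\lambda_{b-1},& z=\zeta_b(y)+\nu,\ \nu\ge0,
\end{cases}
\end{equation}
where in the first line $1\le k<b$ and $\nu_t:=\nu+\beta_k(t)\nu(1-\nu)$. The
functions $\psi_k(y_t)$ and $\eta_k(y_t)$ are holomorphic in $t$ because $\cF'$
is tame. Moreover, $\eta_k(y)=0$ implies $\eta_k(y_t)\equiv0$. Together with
\eqref{slide} this shows that the formulas agree where they overlap.

If $\gamma(0)$ lies on some $H_k$, we let all $\beta_j$ be zero. Otherwise
$\gamma(0)$ lies in the interior of one slab, and only the $\beta_j$ of that slab
is nonzero. For the lower slab put
$\beta_0(t):=g_1(\gamma(t))/g_1(\gamma(0))-1$, and for the upper slab use $g_b$
in the same way. For the slab between $H_k$ and $H_{k+1}$ put
$$
\bar\nu(t):=\frac{g_k(\gamma(t))}{g_k(\gamma(t))-g_{k+1}(\gamma(t))},\qquad
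\beta_k(t):=\frac{\bar\nu(t)-\bar\nu(0)}{\bar\nu(0)(1-\bar\nu(0))}.
$$
Here $g_k(\gamma(t))=s_1(1+\epsilon_1)$ and
$-g_{k+1}(\gamma(t))=s_2(1+\epsilon_2)$, with constants $s_1,s_2>0$ and
$\epsilon_1,\epsilon_2=O(|t|)$. Therefore
$$
\beta_k(t)=\frac{(s_1+s_2)(\epsilon_1-\epsilon_2)}
{s_1(1+\epsilon_1)+s_2(1+\epsilon_2)}=O(|t|).
$$
In all cases the $\beta_j$ are arcs of bounded complexity with
$|\beta_j(t)|\le C|t|\le1/2$.

For real $t$ the signs of all $g_k(\gamma(t))$ are constant and
$y(\gamma(t))=\Psi_t(y(\gamma(0)))$. Hence $\Phi_t(\gamma(0))=\gamma(t)$ for real
$t$, and so for all $t$. The trajectories \eqref{lift} are arcs of bounded
complexity. This proves (i).

\emph{The Lipschitz bound.}
Let $t$ be real. We show that $\Phi_t\circ h$ is $C$-Lipschitz on each closed
slab. This is clear for the lower and the upper slab. Consider two points $(y,z)$
and $(y^*,z^*)$ of another slab, with parameters $\nu$ and $\nu^*$. Tameness
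gives $\eta_k(y_t)\le2\eta_k(y)$, whence
\begin{align*}
|\nu_t\eta_k(y_t)-\nu_t^*\eta_k(y^*_t)|&\le C|\nu-\nu^*|\,\eta_k(y)+C|y-y^*|\\
&\le C|\nu\eta_k(y)-\nu^*\eta_k(y^*)|+C|y-y^*|\\
&\le C|z-z^*|+C|y-y^*|.
\end{align*}
Since $\psi_k\circ\Psi_t$ is $C$-Lipschitz, the assertion follows. Thus
$|\Phi_t(x)-\Phi_t(x^*)|\le C|x-x^*|$ for all real $t$ and all $x,x^*$. The
components of $\Phi_t(x)-\Phi_t(x^*)$ are arcs of bounded complexity.
Lemma~\ref{bern}(i) applied to them yields (ii), for complex $t$ as well.

\emph{Tameness.}
By (ii), for real $t$ the map $\Phi_t$ is a bijection of $\RR^n$, and $\Phi_t$
and $\Phi_t^{-1}$ are $2$-Lipschitz. Let $W\in\cW$. A real trajectory that starts
on $H_k$ has the form $\psi_k(y_t)$. It stays in $W$ or outside $W$, because the
indicator function of $\psi_k^{-1}(W)$ belongs to $\cF'$. A real trajectory that
starts in the interior of a slab stays there by \eqref{lift}, so it never meets
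$\p W$. Hence $\Phi_t(W)=W$.

Lemma~\ref{size} now gives $|P(\Phi_t(x))|\le C|P(x)|$ for all $P\in\cP$ and real
$t$. By Lemma~\ref{bern}(i),
$$
|P(\Phi_t(x))-P(x)|\le C|t|\,|P(x)|,\qquad t\in\DD^1_c.
$$
On a smaller disc of uniform radius every trajectory therefore avoids $\cP$, and
(iii) follows from Lemma~\ref{tame}.
\eop

\section{Analyticity of the solution in polynomial coordinates}

We begin with charts whose coordinates are polynomials. For a finite set $\cQ$ of
polynomials, call $x_0\in\RR^n$ \emph{regular} if no member of $\cQ$ vanishes at
$x_0$. Given such a point and $Q_1,\ldots,Q_n\in\cQ$, we write
\begin{equation}\label{theta}
\Theta(x):=\Big(\frac{Q_1(x)}{Q_1(x_0)}-1,\ldots,\frac{Q_n(x)}{Q_n(x_0)}-1\Big).
\end{equation}

\begin{lemma}\label{chart}
Every finite set of nonzero polynomials on $\RR^n$ is contained in another such
set $\cQ$ with the following property. For each regular point $x_0$ there are
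nonconstant $Q_1,\ldots,Q_n\in\cQ$ and a patch $\varphi:\DD^n_c\to\CC^n$ of
bounded complexity such that $\varphi(0)=x_0$ and
\begin{itemize}
\item[\rm(i)] $|Q(\varphi(t))/Q(x_0)-1|\le C|t|\le1/2$ for all $Q\in\cQ$;
\item[\rm(ii)] $\Theta(\varphi(t))=t$;
\item[\rm(iii)] $\varphi(\Theta(x))=x$ for every $x\in\RR^n$ with
$\Theta(x)\in\II^n_c$ at which all $Q\in\cQ$ have the same signs as at $x_0$.
\end{itemize}
\end{lemma}

\pf
By (i)--(iii) the real graph of $\varphi$ is described by $\Theta(x)=t$ and sign
conditions, so the bound on the complexity is automatic. We argue by induction on
$n$, starting from the trivial case $n=0$, and write $x=(x',x_n)$.

Enlarge the given set to a finite set $\cQ^*$ that contains the polynomial $x_n$
and all nonzero derivatives $\p_n^jQ$ of its members. Let $\Lambda_Q(x')$ be the
leading coefficient of $Q\in\cQ^*$ with respect to $x_n$. Where
$\Lambda_Q\ne0$, factor
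$$
Q(x)=\Lambda_Q(x')\prod_j\big(x_n-a_{Q,j}(x')-{\rm i}\,b_{Q,j}(x')\big),
$$
with the roots in lexicographic order. Elsewhere put $a_{Q,j}=b_{Q,j}=0$. Apply
Lemma~\ref{tame} to the semialgebraic functions $\Lambda_Q$, $a_{Q,j}$, $b_{Q,j}$
and $a_{Q,j}-a_{Q',j'}$. Enlarge the resulting set to a set $\cQ'$ by the
induction hypothesis, and put $\cQ:=\cQ^*\cup\cQ'$.

Let $x_0$ be regular. Then $\Lambda_Q(x_0')\ne0$, since a multiple of $\Lambda_Q$
belongs to $\cQ^*$. Let $\varphi'(t')$ be the chart at $x_0'$. All the functions
just listed are tame along it, and we regard them as functions of $t'$. Among all
$a_{Q,j}$ let $a^*$ be one whose value at $t'=0$ is nearest to $x_{0,n}$, and put
$$
\hat x(t'):=x_{0,n}+a^*(t')-a^*(0).
$$
For any root $a+{\rm i}b$ we have $|a^*(0)-a(0)|\le2|x_{0,n}-a(0)|$. By the
tameness of $a^*-a$ and of $b$, the factor $\hat x-a-{\rm i}b$ differs from its
value at $t'=0$ by at most $C|t'|$ times the modulus of that value. Consequently
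\begin{equation}\label{section}
Q(\varphi'(t'),\hat x(t'))=Q(x_0)(1+O(|t'|)),\qquad Q\in\cQ^*.
\end{equation}

Let $\rho$ be the minimum of $|Q(x_0)/\p_nQ(x_0)|$ over all $Q\in\cQ^*$ that
depend on $x_n$, and let it be attained at $Q_n$. Then
$\rho^j|\p_n^jQ(x_0)|\le|Q(x_0)|$ for all $j$ and all $Q\in\cQ^*$. By Taylor's
formula in $w$ and \eqref{section}, the functions
$$
F_Q(t',w):=Q(\varphi'(t'),\hat x(t')+\rho w)/Q(x_0),\qquad Q\in\cQ^*,
$$
are holomorphic and uniformly bounded on $\DD^n_c$, and real at real points. They
satisfy $F_Q(0)=1$ and $\p_wF_{Q_n}(0)=\pm1$. By the implicit function theorem
the equation $F_{Q_n}(t',w)=1+t_n$ has a holomorphic solution $w(t)=O(|t|)$ on a
polydisc of uniform radius, and $w(t)$ is real for real $t$. The map
$\varphi(t):=(\varphi'(t'),\hat x(t')+\rho w(t))$ satisfies (i) and (ii).

Let $x$ be as in (iii) and $t=\Theta(x)$. By induction $x'=\varphi'(t')$. The
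numbers $x_n$ and $\varphi_n(t)$ both lie in the set where the derivatives
$\p_n^jQ_n(x',\cdot)$, $j\ge1$, have the same signs as $\p_n^jQ_n(x_0)$. By
Thom's lemma \cite{BPR} this set is an interval. The polynomial $Q_n(x',\cdot)$
is strictly monotone on it and has the same value at both points, so
$x_n=\varphi_n(t)$.
\eop

Along with $u$ we treat a smooth substitute for $1/\delta$, which will be needed
in Section~5. Let
$$
\omega(x):=\int_{\RR^n}\big(|x-y|^2+\delta(y)^2\big)^{-(n+1)/2}dy,\qquad x\in\Omega.
$$
The quantities $|x-y|+\delta(y)$ and $|x-y|+\delta(x)$ agree within a factor of
two. The integrand changes by a bounded factor when $x$ moves in a complex ball
of radius $c\delta(x)$. Hence $\omega$ is real analytic, and
\begin{equation}\label{omega}
c/\delta\le\omega\le C/\delta,\qquad |\p^\alpha\omega|\le C_\alpha\delta^{-1-|\alpha|}.
\end{equation}

From now on $\cQ_0$ denotes the set given by Theorem~\ref{motion} for
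$\cF=\{\delta\}$. It depends only on $\Omega$.

\begin{lemma}\label{arcs}
Assume {\rm(a)--(c)}. Let $\gamma$ be an arc that avoids $\cQ_0$, with
$x_0:=\gamma(0)\in\Omega$. Then $u\circ\gamma$ and $\omega\circ\gamma$ extend
holomorphically to $\DD^1_c$, where
$$
|u\circ\gamma|\le C\delta(x_0)^{-n/2},\qquad |\omega\circ\gamma|\le C\omega(x_0).
$$
\end{lemma}

\pf
Let $\Phi_t$ be the motion of Theorem~\ref{motion}. For real $t$ it is a
bi-Lipschitz bijection of $\RR^n$. It maps $\Omega=\{\delta>0\}$ onto itself
because $\delta$ is tame. As $\Omega$ is bounded, Lemma~\ref{bern}(i) gives
$|\Phi_t(x)-x|\le C|t|$ for $x\in\Omega$ and complex $t$. By Cauchy's formula and
Theorem~\ref{motion}(ii), the $j$-th Taylor coefficient of $\Phi_t$ with respect
to $t$ has Lipschitz constant at most $C^j$. Thus the Jacobian matrix
$\nabla\Phi_t$ is a holomorphic function of $t$ with values in $L^\infty(\RR^n)$,
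and $\nabla\Phi_t=I+O(|t|)$.

For real $t$, composition with $\Phi_t$ is an automorphism of $H^1_0(\Omega)$. A
change of variables in \eqref{pde} shows that $U_t:=u\circ\Phi_t$ satisfies
$$
a_t(U_t,v)=\int_\Omega(f\circ\Phi_t)\cdot v\,\det\nabla\Phi_t\,dx,\qquad v\in H^1_0(\Omega).
$$
The coefficients of $a_t$ are sums of products of $A_{\alpha\beta}\circ\Phi_t$,
entries of $(\nabla\Phi_t)^{-1}$, and $\det\nabla\Phi_t$. By (b) these
coefficients and the right hand side are holomorphic in $t\in\DD^1_c$ with values
in $L^\infty(\Omega)$, and $a_t=a+O(|t|)$. By (c) and a Neumann series,
$t\mapsto U_t$ extends to a holomorphic map from $\DD^1_c$ into the
complexification of $H^1_0(\Omega)$, with norm at most $C$.

It remains to evaluate $U_t$ at $x_0$. Let $m_j(t)$ be the mean value of $U_t$
over the ball of radius $2^{-j}\delta(x_0)$ about $x_0$, $j\ge1$, and let
$M:=\delta(x_0)^{-n/2}$. The $m_j$ are holomorphic, and $|m_j|\le CM2^{jn/2}$ on
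$\DD^1_c$. For real $t$, \eqref{interior} and
$\delta\circ\Phi_t\ge\delta/2$ show that $U_t$ is Lipschitz on these balls with
constant $CM/\delta(x_0)$. Hence
$$
|m_j(t)-u(\gamma(t))|\le CM2^{-j}\quad\text{for real }t.
$$
Apply the two constants theorem to $m_{j+1}-m_j$ in the upper and the lower half
of $\DD^1_c$. On a smaller disc of uniform radius the harmonic measure of the
real diameter is at least $1-1/(n+3)$, and there $|m_{j+1}-m_j|\le CM2^{-j/2}$.
So the $m_j$ converge to the required extension of $u\circ\gamma$.

For $\omega$ we substitute $\Phi_t(y)$ for $y$ and obtain, for real $t$,
$$
\omega(\gamma(t))=\int_{\RR^n}\Big(\sum_i(\Phi_t(x_0)-\Phi_t(y))_i^2
+\delta(\Phi_t(y))^2\Big)^{-(n+1)/2}\det\nabla\Phi_t(y)\,dy.
$$
By Theorem~\ref{motion}(ii) and (iii) the integrand is holomorphic in $t$ and
equals its value at $t=0$ times $1+O(|t|)$. This gives the second assertion.
\eop

Add to $\cQ_0$ polynomials that define $\Omega$, and let $\cQ$ be the enlargement
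given by Lemma~\ref{chart}. We discard its constant members, which play no
further role. The set $\cQ$ depends only on $\Omega$. For a regular point $x_0$
and $0<\eta<1$ put
$$
K_\eta(x_0):=\{x\in\RR^n:|Q(x)/Q(x_0)-1|<\eta\text{ for all }Q\in\cQ\}.
$$
This set lies in $\Omega$ if $x_0\in\Omega$, and outside $\Omega$ otherwise.

\begin{theorem}\label{reg}
Assume {\rm(a)--(c)}. There are $\eta,C>0$ with the following property. For every
regular point $x_0\in\Omega$ there are $Q_1,\ldots,Q_n\in\cQ$ and holomorphic
functions $G$ and $G_\omega$ on $\DD^n_\eta$ such that, with $\Theta$ as in
\eqref{theta},
$$
u=G\circ\Theta\quad\text{and}\quad\omega=G_\omega\circ\Theta\quad\text{on }K_\eta(x_0),
$$
and for all $t\in\DD^n_\eta$,
$$
|G(t)|\le C\delta(x_0)^{-n/2},\qquad |G_\omega(t)/\omega(x_0)-1|\le C|t|\le1/2.
$$
\end{theorem}

\pf
Let $\varphi$ be the chart of Lemma~\ref{chart}. It maps $\II^n_c$ into $\Omega$,
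so $u\circ\varphi$ and $\omega\circ\varphi$ are real analytic there. For every
real unit vector $\xi$, the arc $t\mapsto\varphi(t\xi)$ has bounded complexity
and avoids $\cQ_0$. By Lemma~\ref{arcs} and (P), the Taylor series of
$u\circ\varphi$ and $\omega\circ\varphi$ converge on a polydisc of uniform
radius. Their sums $G$ and $G_\omega$ are bounded by $C\delta(x_0)^{-n/2}$ and
$C\omega(x_0)$, and agree with the two functions at the real points of the
polydisc. The last estimate follows from the Schwarz lemma. For
$x\in K_\eta(x_0)$ we have $x=\varphi(\Theta(x))$ by Lemma~\ref{chart}(iii).
\eop

In view of \eqref{omega}, the theorem also shows that
\begin{equation}\label{comparable}
c\,\delta(x_0)\le\delta(x)\le C\delta(x_0),\qquad x\in K_\eta(x_0).
\end{equation}
This holds trivially for regular points outside $\Omega$ as well.

\section{Numerical solution of elliptic equations}

\subsection{The Galerkin method}

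Let $\tri_\ell$ be the partition of Section~2 for the set $\cQ$ just constructed.
The Galerkin solution $u_\ell\in S^r_{d,0}(\tri_\ell)$ is defined by
$$
a(u_\ell,s)=\int_\Omega f\cdot s\,dx\quad\text{for all }s\in S^r_{d,0}(\tri_\ell).
$$
To estimate its error we need to know that little of the energy of $u$ is located
near the boundary. This follows from Hardy's inequality by a standard weighted
energy argument.

\begin{lemma}\label{hardy}
Assume {\rm(b)--(d)}. There is $\theta\in(0,1)$ such that
$\delta^{-\theta}\nabla u$ and $\delta^{-1-\theta}u$ belong to $L^2(\Omega)$.
\end{lemma}

\pf
For $\epsilon>0$ let $w:=(\delta+\epsilon)^{-\theta}$ and $z:=wu\in H^1_0(\Omega)$.
We have $|\nabla w|\le\theta w/\delta$ and $w\le C/\delta$. The product rule and
(d) give
$$
|a(z,z)-a(u,wz)|\le C\theta\|z\|^2_{H^1(\Omega)},\qquad
|a(u,wz)|=\Big|\int_\Omega f\cdot wz\,dx\Big|\le C\|z\|_{H^1(\Omega)},
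$$
with $C$ independent of $\theta$ and $\epsilon$. For small $\theta$, (c) yields
$\|z\|_{H^1(\Omega)}\le C$. By (d), the functions $wu/\delta$ and $w\nabla u$ are
then bounded in $L^2(\Omega)$, and we let $\epsilon\to0$.
\eop

\begin{theorem}\label{main}
Assume {\rm(a)--(d)} and let $r\ge0$. For every $\sigma>1$ close enough to $1$
there are $\mu,b,C>0$ such that
\begin{equation}\label{best}
\inf_{s\in S^r_{d,0}(\tri_\ell)}\|u-s\|_{H^1(\Omega)}\le C\exp(-b\ell)
\qquad\text{for all }\ell\ge1,\ d\ge\mu\ell.
\end{equation}
In particular, for $d=\lceil\mu\ell\rceil$ and $N:=\dim S^r_{d,0}(\tri_\ell)$
there are $b',C'>0$, independent of $\ell$, with
$$
\|u-u_\ell\|_{H^1(\Omega)}\le C'\exp\big(-b'N^{1/(2n)}\big).
$$
\end{theorem}

\pf
The second statement follows from \eqref{best}, C\'ea's lemma and \eqref{dim}. To
prove \eqref{best} we may assume that $\ell$ is large. With $D,\tau,L,E$ as in
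\eqref{param}, we set
$$
m:=D+2,\qquad M:=m+n,\qquad \eps:=\tau^{1/(M+1)}.
$$
All constants below are independent of $\ell$.

\emph{Step 1: damping near the boundary.}
Let
$$
\kappa:=\frac1{1+(\eps\omega)^M},\qquad v:=\kappa u\ \text{ in }\Omega,\qquad
v:=0\ \text{ outside }\Omega.
$$
By \eqref{omega} we have $0\le1-\kappa\le C(\eps/\delta)^\theta$ and
$|\nabla\kappa|\le C(1-\kappa)/\delta$. So Lemma~\ref{hardy} gives
\begin{equation}\label{uv}
\|u-v\|_{H^1(\Omega)}\le C\eps^\theta.
\end{equation}
Also $|\p^\alpha\kappa|\le C_\alpha\delta^{-|\alpha|}\kappa$ and
$\kappa\le C(\delta/\eps)^M$. Combining this with \eqref{interior}, we get
\begin{equation}\label{vbound}
|\p^\alpha v|\le C\eps^{-M}\delta^{m-|\alpha|+n/2},\qquad|\alpha|\le m.
\end{equation}
Hence $v\in C^m(\RR^n)$, with norm at most $C\eps^{-M}$.

Decrease $\eta$ in Theorem~\ref{reg} so that $G_\omega^M$ always has positive
real part on $\DD^n_\eta$. Then $|1+(\eps G_\omega)^M|\ge1$. For each regular
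$x_0\in\Omega$ we therefore have
\begin{equation}\label{vhol}
v=V\circ\Theta\ \text{ on }K_\eta(x_0),\qquad |V|\le C\delta(x_0)^{-n/2}\ \text{ on }\DD^n_\eta,
\end{equation}
with $V$ holomorphic, uniformly in $\eps$. We now require $\sigma^2<1+\eta/4$.

\emph{Step 2: a partition of unity.}
Let $\chi$ be the nondecreasing $C^r$ function on $\RR$ that equals $0$ on
$(-\infty,1]$, equals $1$ on $[\sigma,\infty)$, and is a polynomial of degree
$2r+1$ in between. Let $\mathcal B$ be the set of the functions
$$
\xi\mapsto\chi(\pm\sigma^{-k}\xi)-\chi(\pm\sigma^{-k-1}\xi),\qquad -L\le k\le L-2.
$$
They are nonnegative, with supports in $\pm[\sigma^k,\sigma^{k+2}]$. Their sum is
at most $1$, and equals $1$ for $\sigma^{1-L}\le|\xi|\le\sigma^{L-1}$. For
$\bb=(b_Q)_{Q\in\cQ}\in\mathcal B^{\cQ}$ put
$$
B_\bb(x):=\prod_{Q\in\cQ}b_Q(Q(x)),\qquad B:=\sum_\bb B_\bb.
$$

We claim that for each $x\in\Omega$ there is $e\in E$ with $B(x+\tau e)=1$. Let
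$\Pi$ be the product of all $Q\in\cQ$. The polynomial $e\mapsto\Pi(x+\tau e)$ has
degree $D$, and its part of degree $D$ is $\tau^D$ times that of $\Pi$. As no
nonzero element of $\PP_D$ vanishes on $E$, some $e\in E$ satisfies
$|\Pi(x+\tau e)|\ge c\tau^D$. All factors of $\Pi$ are bounded at such points, so
$c\tau^D\le|Q(x+\tau e)|\le C$ for all $Q\in\cQ$. Since $\sigma^{-L}=\tau^{D+1}$,
the claim follows for large $\ell$.

Order the set $E$ in any way, and define
$$
N_{e,\bb}(x):=B_\bb(x+\tau e)\prod_{e'<e}\big(1-B(x+\tau e')\big).
$$
On $\Omega$ the sum of these functions is $1-\prod_{e}(1-B(x+\tau e))=1$. They
are $C^r$ piecewise polynomials of bounded degree on $\tri_\ell$ with values in
$[0,1]$. Each point lies in a bounded number of their supports, and
\begin{equation}\label{pu}
|\nabla N_{e,\bb}|\le C\tau^{-D-1}\quad\text{on }\Omega.
\end{equation}

\emph{Step 3: local polynomials.}
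For each nonzero $B_\bb$ choose $x_0\in\supp B_\bb$. This point is regular,
$|Q(x_0)|\ge\tau^{D+1}$ for all $Q\in\cQ$, and
$\supp B_\bb\subset K_{\eta/4}(x_0)$. By \eqref{comparable} we can fix $C_1\ge1$
such that $\delta(x_0)>C_1\tau$ implies $\delta\ge\tau$ on $\supp N_{e,\bb}$ for
all $e\in E$. We construct polynomials $s_{e,\bb}$ that satisfy
\begin{equation}\label{local}
|v-s_{e,\bb}|+\tau|\nabla(v-s_{e,\bb})|\le C\eps^{-M}\tau^m
\quad\text{on }\supp N_{e,\bb}.
\end{equation}

If $\delta(x_0)\le C_1\tau$, then $\delta\le C\tau$ on $\supp N_{e,\bb}$ by
\eqref{comparable}. In this case we take $s_{e,\bb}:=0$, and \eqref{local}
follows from \eqref{vbound}.

Otherwise let $V_p$ be the Taylor polynomial of degree $p$ of the function $V$ in
\eqref{vhol}, and let $g:=V_p\circ\Theta\in\PP_{Dp}$. We have
$|V-V_p|\le C\tau^{-n/2}2^{-p}$ on $\DD^n_{\eta/2}$. By Cauchy's estimates the
same bound holds on $\DD^n_{\eta/4}$ for the derivatives of order at most $m$.
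The derivatives of $\Theta$ are bounded by $C\tau^{-D-1}$ on $\Omega$. Hence
$$
|\p^\alpha(v-g)|\le C\tau^{-n/2-m(D+1)}2^{-p}\le\tau^m
\quad\text{on }\supp B_\bb,\quad|\alpha|\le m,
$$
for a suitable $p\le C\ell$. We undo the shift by Taylor's formula, setting
$$
s_{e,\bb}(x):=\sum_{|\alpha|<m}\frac{(-\tau e)^\alpha}{\alpha!}\,\p^\alpha g(x+\tau e).
$$
The same sum formed with $v$ in place of $g$ differs from $v(x)$ by at most
$C\tau^m\|v\|_{C^m}$. Its gradient differs from $\nabla v(x)$ by at most
$C\tau^{m-1}\|v\|_{C^m}$. Since $x+\tau e\in\supp B_\bb$ for
$x\in\supp N_{e,\bb}$, we obtain \eqref{local}.

\emph{Step 4: conclusion.}
The function
$$
s:=\sum_{e,\bb}N_{e,\bb}\,s_{e,\bb}
$$
is a $C^r$ piecewise polynomial on $\tri_\ell$ of degree at most $\mu\ell$, for a
constant $\mu$. It vanishes where $\delta<\tau$, so it belongs to
$S^r_{d,0}(\tri_\ell)$. On $\Omega$ we have
$v-s=\sum N_{e,\bb}(v-s_{e,\bb})$. Thus \eqref{pu} and \eqref{local} give
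$$
\|v-s\|_{W^{1,\infty}(\Omega)}\le C\eps^{-M}\tau^{m-D-1}=C\eps^{-M}\tau=C\eps.
$$
Together with \eqref{uv} this yields
$\|u-s\|_{H^1(\Omega)}\le C\sigma^{-\theta\ell/(M+1)}$, which is \eqref{best}.
\eop

\subsection{Implementation issues and open problems}

The proof uses only the span of the products $N_{e,\bb}\,q$, where $q$ is a
polynomial and $N_{e,\bb}$ is supported in $\Omega$. Theorem~\ref{main} therefore
holds for this subspace too. It has an explicit generating system of locally
supported functions, and no smoothness conditions have to be solved. We do not
claim that this system is a stable basis, and a counterpart of the
Bernstein-B\'ezier bases of \cite{DKS,DS} remains to be found. In contrast to
those papers, the interior faces of our partitions are curved. The set $\cQ$
produced by the proof can be very large, and we have not estimated the constants.

The exponent $1/(2n)$ is smaller than the exponents $1/3$ and $1/5$ known for
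polygons and for polyhedra with flat faces. We grade towards every hypersurface
$Q=0$, including the smooth parts of the boundary, and this costs a factor $\ell$
in the number of cells. We do not know whether $1/(2n-1)$ can be reached on all
the domains considered here.

Finally, Theorem~\ref{main} concerns linear equations in divergence form. It
applies on all the test domains of \cite{DS}, but it does not cover the
Monge-Amp\`ere equation solved there. That equation does not keep its form under
a merely Lipschitz change of variables, so Lemma~\ref{arcs} would need a
different proof.

\begin{thebibliography}{99}

\bibitem{BG88a}
I. Babu\v{s}ka and B. Q. Guo, Regularity of the solution of elliptic problems
with piecewise analytic data. Part I, {\sl SIAM J. Math. Anal.}, 19 (1988),
172--203.

\bibitem{BG88b}
I. Babu\v{s}ka and B. Q. Guo, The $h$-$p$ version of the finite element method
for domains with curved boundaries, {\sl SIAM J. Numer. Anal.}, 25 (1988),
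837--861.

\bibitem{BG96}
I. Babu\v{s}ka and B. Q. Guo, Approximation properties of the $h$-$p$ version of
the finite element method, {\sl Comput. Methods Appl. Mech. Engrg.}, 133 (1996),
319--346.

\bibitem{BPR}
S. Basu, R. Pollack and M.-F. Roy, Algorithms in Real Algebraic Geometry, 2nd
ed., Springer, Berlin, 2006.

\bibitem{BN}
G. Binyamini and D. Novikov, Complex cellular structures, {\sl Ann. of Math.},
190 (2019), 145--248.

\bibitem{BoG}
D. Boffi and L. Gastaldi, Finite element approximation on piecewise smooth
domains, \url{arXiv:2610.31822}.

\bibitem{CSZ}
A. Cohen, Ch. Schwab and J. Zech, Shape holomorphy of the stationary
Navier-Stokes equations, {\sl SIAM J. Math. Anal.}, 50 (2018), 1720--1752.

\bibitem{CDN}
M. Costabel, M. Dauge and S. Nicaise, Analytic regularity for linear elliptic
systems in polygons and polyhedra, {\sl Math. Models Methods Appl. Sci.}, 22
(2012), 1250015.

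\bibitem{DKS}
O. Davydov, G. Kostin and A. Saeed, Polynomial finite element method for domains
enclosed by piecewise conics, \url{arXiv:1510.00849}.

\bibitem{DS}
O. Davydov and A. Saeed, $C^1$ quintic splines on domains enclosed by piecewise
conics and numerical solution of fully nonlinear elliptic equations,
\url{arXiv:1602.05467}.

\bibitem{DY}
O. Davydov and W. P. Yeo, Approximation by $C^1$ splines on piecewise conic
domains, \url{arXiv:1612.02032}.

\bibitem{Hay}
W. K. Hayman, Multivalent Functions, 2nd ed., Cambridge University Press, 1994.

\bibitem{HRW}
K. H\"ollig, U. Reif and J. Wipper, Weighted extended B-spline approximation of
Dirichlet problems, {\sl SIAM J. Numer. Anal.}, 39 (2001), 442--462.

\bibitem{Lew}
J. L. Lewis, Uniformly fat sets, {\sl Trans. Amer. Math. Soc.}, 308 (1988),
177--196.

\bibitem{MB}
J. M. Melenk and I. Babu\v{s}ka, The partition of unity finite element method:
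basic theory and applications, {\sl Comput. Methods Appl. Mech. Engrg.}, 139
(1996), 289--314.

\bibitem{Mor}
C. B. Morrey, Multiple Integrals in the Calculus of Variations, Springer, New
York, 1966.

\bibitem{Mos}
T. Mostowski, Lipschitz equisingularity, {\sl Dissertationes Math.}, 243 (1985).

\bibitem{Par}
A. Parusi\'nski, Lipschitz stratification of subanalytic sets, {\sl Ann. Sci.
\'Ecole Norm. Sup.}, 27 (1994), 661--696.

\bibitem{PP}
A. Parusi\'nski and L. P\u{a}unescu, Arc-wise analytic stratification, Whitney
fibering conjecture and Zariski equisingularity, {\sl Adv. Math.}, 309 (2017),
254--305.

\bibitem{RY}
N. Roytwarf and Y. Yomdin, Bernstein classes, {\sl Ann. Inst. Fourier}, 47
(1997), 825--858.

\bibitem{SS}
D. Sch\"otzau and Ch. Schwab, Exponential convergence for $hp$-version and
spectral finite element methods for elliptic problems in polyhedra, {\sl Math.
Models Methods Appl. Sci.}, 25 (2015), 1617--1661.

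\bibitem{SSW}
D. Sch\"otzau, Ch. Schwab and T. P. Wihler, $hp$-dGFEM for second order elliptic
problems in polyhedra II: Exponential convergence, {\sl SIAM J. Numer. Anal.}, 51
(2013), 2005--2035.

\bibitem{Val}
G. Valette, Lipschitz triangulations, {\sl Illinois J. Math.}, 49 (2005),
953--979.

\bibitem{War}
H. E. Warren, Lower bounds for approximation by nonlinear manifolds, {\sl Trans.
Amer. Math. Soc.}, 133 (1968), 167--178.

\bibitem{Yom}
Y. Yomdin, Analytic reparametrization of semi-algebraic sets, {\sl J.
Complexity}, 24 (2008), 54--76.

\end{thebibliography}
\end{document}
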